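\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\Omega$ be an open subset of a Carnot group of homogeneous dimension $n+1$, and let $\omega$ be the harmonic measure of a sub-Laplacian in $\Omega$. We prove that if $\omega$ is absolutely continuous with respect to $\HH^n$ on a set $E$ with $\HH^n(E)<\infty$, then $\omega|_E$ is concentrated on countably many intrinsic $C^1$ hypersurfaces. Nothing is assumed about the group, the geometry of $\Omega$, or the lower density of $E$. In particular, this solves the one-phase problem for harmonic measure in the first Heisenberg group. The proof starts from a bound for the Riesz transform of $\omega$ in terms of the Green function. This bound is turned into rectifiability by a free boundary argument which needs no maximum principle for the gradient.
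\end{abstract}

\title{Harmonic measure and rectifiability in general domains of Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper deals with the one-phase problem for the harmonic measure of a sub-Laplacian: does absolute continuity with respect to the Hausdorff measure of codimension one force rectifiability? We show that it does, in every Carnot group and for every open set.

Let $\G$ be a Carnot group of homogeneous dimension $n+1\geq3$, let $\LL=\sum_iX_i^2$ be a sub-Laplacian on $\G$, and let $\HH^n$ be the Hausdorff measure for the Carnot-Carath\'eodory distance. We call a measure \emph{$n$-rectifiable} if it is absolutely continuous with respect to $\HH^n$ and is concentrated on countably many intrinsic $C^1$ hypersurfaces. The precise definitions are in Section \ref{sec2}. Our main theorem reads as follows.

\begin{theorem}\label{teo1}
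Let $\Omega\subsetneq\G$ be open, and let $\omega$ be the harmonic measure for $\LL$ in $\Omega$ with some fixed pole. Let $E\subset\partial\Omega$ be a Borel set with $\HH^n(E)<\infty$.
\begin{itemize}
\item[(a)] If $\omega|_E\ll\HH^n|_E$, then $\omega|_E$ is $n$-rectifiable.
\item[(b)] If $\HH^n|_E\ll\omega|_E$, then $\HH^n|_E$ is $n$-rectifiable.
\end{itemize}
\end{theorem}

In particular, $\omega$ and $\HH^n$ are mutually singular on every purely unrectifiable set of finite $\HH^n$ measure. Notice that there is no corkscrew, Harnack chain or capacity condition on $\Omega$, that $\omega$ may be non-doubling, and that the step of $\G$ is arbitrary.

For $\G=\R^{n+1}$, Theorem \ref{teo1} is due to Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM3TV}. Quantitative versions were obtained by Mourgoglou and Tolsa \cite{MT} and by Hofmann, Le, Martell and Nystr\"om \cite{HLMN}. The theorem has since been extended to uniformly elliptic operators with H\"older or Dini type coefficients \cite{PPT}, \cite{MMP}, and there is a quantitative analogue for the heat equation \cite{BHMN}. See \cite{To} for a recent survey.

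In non-abelian groups the literature goes in the opposite direction. Absolute continuity, or solvability of the Dirichlet problem, has been deduced from geometric assumptions by Capogna, Garofalo and Nhieu \cite{CGN} and by Orponen and Villa \cite{OV}, among others. We know of no published version of Theorem \ref{teo1} in such a group, even for AD-regular boundaries in the first Heisenberg group $\mathbb H^1$.

Our starting point is the idea behind the Key Lemma 7.1 of \cite{MT}, which in turn comes from \cite{AHM3TV}. Up to a harmless term, the Riesz transform of $\omega$ is the gradient of the Green function. Hence it is bounded at the places and scales where $\omega$ has growth of degree $n$. This idea survives in $\G$ (see the Key Lemma \ref{key}), but the rest of the Euclidean argument does not. That argument continues with a $Tb$ theorem and with the theorem of Nazarov, Tolsa and Volberg \cite{NToV1}, \cite{NToV2}, whose proof uses the antisymmetry of the Riesz kernel and the maximum principle for Riesz transforms. In $\G$ the kernel need not be antisymmetric, and horizontal derivatives of harmonic functions need not be harmonic. Moreover, Chousionis, Li and Young \cite{CLY} have shown that the Riesz transform is unbounded on some intrinsic Lipschitz graphs in $\mathbb H^1$.

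We use the bound for the Riesz transform in another way: it allows us to replace the Green function by a Lipschitz function, which we then study as a solution of a free boundary problem. This gives the following more general result. Here $\Theta^*(\mu,z)=\limsup_{r\to0}r^{-n}\mu(B(z,r))$.

\begin{theorem}\label{teo2}
Let $u\geq0$ be subharmonic in an open subset of $\G$, and let $\mu=\LL u$. Then the restriction of $\mu$ to
$$\{z:\ u(z)=0,\ 0<\Theta^*(\mu,z)<\infty\}$$
is $n$-rectifiable.
\end{theorem}

Let us describe the proof. At a typical point we take the largest slope of a linear function lying below some blow-up, and we normalize it to be $1$. Then all the blow-ups satisfy $|\nabla u|\leq1$ on their free boundaries in the viscosity sense, and one of them is linear in a half-space. Starting from there, we go down in scale as long as $u$ remains $\ve$-flat from one side. Wherever flatness is lost, the flux of $u$ has a deficit of order $\ve$, and by maximality this cannot be compensated elsewhere. On the other hand, the total deficit is conserved up to a square function of $\nabla^2u$, which we show to be $O(\ve^2)$. So flatness is seldom lost. In $\R^{n+1}$ the square function estimate would follow from $\Delta|\nabla u|^2=2|\nabla^2u|^2$. In $\G$ the corresponding quadratic form has no sign, and we prove that it is coercive after averaging over many scales.

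Several ingredients are borrowed. Blowing up where the slope is maximal goes back to Alt and Caffarelli \cite{AC}, and the linearization to a Neumann problem follows De Silva \cite{DeS}. Square functions of the Green function are used in \cite{LV}, \cite{HLMN} and \cite{BHMN}. The regularization of the stopping scale is in the style of David and Semmes \cite{DS}, and suppressed kernels were introduced by Nazarov, Treil and Volberg \cite{NTrV}.

The paper is organized as follows. Section \ref{sec2} fixes the notation, and Section \ref{sec3} contains the linear theory in a half-space. The Main Lemma \ref{main} is stated in Section \ref{sec4} and proved in Sections \ref{sec5}--\ref{sec9}. The Key Lemma is in Section \ref{sec10}, and the two theorems are deduced in Section \ref{sec11}.

\section{Notation and preliminaries}\label{sec2}

\subsection{Generalities}
The symbols $\lesssim$ and $\approx$ denote inequalities up to multiplicative constants, which may always depend on $\G$ and $\LL$.

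The Lie algebra of $\G$ is stratified as $V_1\oplus\dots\oplus V_\kappa$, and $(X_i)$ is a basis of $V_1$, which we declare orthonormal. We regard the elements of the Lie algebra as left invariant vector fields; they are divergence free. We write $\nabla g=(X_ig)_i$ and $X^I=X_{i_1}\cdots X_{i_k}$, with $|I|=k$. Every $T\in V_k$ is a linear combination of the $X^I$ with $|I|=k$.

The Carnot-Carath\'eodory distance is $d$, and we set $|p|=d(0,p)$ and $B_r=B(0,r)$. A ball of radius $r$ has Haar measure $cr^{n+1}$. The norms $|\cdot|_E$ and $\|\cdot\|_{C^k}$ are the Euclidean ones in exponential coordinates. If $D_r$ denotes the dilations, we put
$$U_{z,r}(q)=r^{-1}U(z\,D_rq).$$
Measures are rescaled accordingly, with the factor $r^{-n}$.

\subsection{Half-spaces}
For $b\in V_1$, let $\ell_b:\G\to\R$ be the homomorphism with $\nabla\ell_b=b$. A function $\ell_b+c$ is called \emph{affine}. Given a unit vector $\nu\in V_1$, consider the subgroup $W=\{\ell_\nu=0\}$. Each point can be written uniquely as $p=y\exp(x\nu)$, where $y=\pi(p)\in W$ and $x=\ell_\nu(p)$ is the signed distance to $W$. In these coordinates the Haar measure is $dy\,dx$, the field $\nu$ is $\partial_x$, and
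\begin{equation}\label{split}
\LL=\partial_x^2+\mathcal A(x),
\end{equation}
where $\mathcal A(x)$ is a second order operator in $y$ with polynomial coefficients. Left translations by elements of $W$ preserve $x$. By Fubini, $|\pi(B(p,r))|\approx r^n$.

We write $B_r^+=B_r\cap\{x>0\}$. This set is connected, as one sees by dilating towards the origin. The space $H^1(B_r^+)$ consists of the $g\in L^2$ with $\nabla g\in L^2$. Since $\partial_xg\in L^2$, such functions have traces on $W$. All our estimates in half-spaces are uniform in $\nu$.

\subsection{Harmonic functions}
The words harmonic and subharmonic refer to $\LL$. We use freely Harnack's inequality, the maximum principle, the Riesz decomposition and the interior estimates for $\LL g=f$; see \cite{BLU} and \cite{Ho}. We also need H\"ormander's inequality \cite{Ho}: for some $\alpha_0>0$, the Euclidean $H^{\alpha_0}$ norm of a function $g$ supported in a fixed ball is at most $C(\|g\|_2+\|\nabla g\|_2)$.

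If $K$ is a compact subset of a connected open set $O$, the Poincar\'e inequality \cite{Je} gives
\begin{equation}\label{poinc}
\inf_c\int_K|g-c|^j\leq C(K,O)\int_O|\nabla g|^j,\qquad j=1,2.
\end{equation}
Combining this with Hardy's inequality in the variable $x$, for $r<r'$ and $g$ smooth up to $W$ we get
\begin{equation}\label{hardy}
\inf_c\int_{B_r^+}|g-c|^2\leq C(r,r')\int_{B_{r'}^+}x^2|\nabla g|^2.
\end{equation}

\subsection{Measures and Riesz transforms}
Let $\EE>0$ be the fundamental solution of $-\LL$, which is homogeneous of degree $1-n$. The Riesz transform of a measure $\mu$ is $\RR\mu(p)=\int(\nabla\EE)(q^{-1}p)\,d\mu(q)$.

The harmonic measure $\omega$ of $\Omega$ with pole $p_0$ is the balayage of $\delta_{p_0}$ onto $\Omega^c$. The Green function
\begin{equation}\label{green}
G(p)=\EE(p_0^{-1}p)-\int\EE(q^{-1}p)\,d\omega(q)
\end{equation}
is non-negative and subharmonic in $\G\setminus\{p_0\}$, where $\LL G=\omega$. It vanishes on $\Omega^c$ outside a polar set, and $\omega$ does not charge polar sets (see \cite{BH}, \cite{BLU}). Thus $G=0$ at $\omega$-almost every point.

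For a Radon measure $\sigma$, a Borel set $S$ and $t>0$, we have \cite[2.10.19]{Fe}
\begin{align}
\Theta^*(\sigma,\cdot)\geq t\ \text{ on }S&\quad\Longrightarrow\quad t\,\HH^n(S)\lesssim\sigma(S),\label{dens1}\\
\Theta^*(\sigma,\cdot)\leq t\ \text{ on }S&\quad\Longrightarrow\quad\sigma(S)\lesssim t\,\HH^n(S).\label{dens2}
\end{align}
In particular, if $\sigma(S)=0$, then $\Theta^*(\sigma,\cdot)=0$ at $\HH^n$-almost every point of $S$.

\subsection{Rectifiability}\label{subrect}
An \emph{intrinsic $C^1$ hypersurface} is a set which is locally of the form $\{g=0\}$, where $g$ and $\nabla g$ are continuous and $\nabla g\neq0$. We will use the following case of Whitney's extension theorem in Carnot groups \cite{FSS}, \cite{VP}. Let $F$ be compact, let $\nu:F\to V_1$ be continuous with $|\nu|=1$, and suppose that
$$\ell_{\nu(z)}(z^{-1}z')=o(d(z,z'))\quad\text{uniformly for }z,z'\in F.$$
Then $F$ is contained in an intrinsic $C^1$ hypersurface.

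\section{Some general estimates concerning the Neumann problem}\label{sec3}

In this section $\nu$ is fixed. We say that $w_0,\dots,w_N\in H^1(B_r^+)$ form a \emph{chain} if
$$\int_{B_r^+}\nabla w_k\cdot\nabla\vphi=\int_Ww_{k+1}\,\vphi\,dy\qquad(0\leq k<N)$$
for all $\vphi\in H^1(B_r^+)$ vanishing near $\partial B_r$. For example, a harmonic function $w$ with $\partial_xw=0$ on $W$ gives the chain $w,0,\dots,0$. The first lemma is a variant of the regularity theorem of Kohn and Nirenberg \cite{KN}.

\begin{lemma}\label{chain}
For each $j$ there is $N$ such that, if $r<r'$, every chain $w_0,\dots,w_N$ in $B_{r'}^+$ satisfies
$$\|w_0\|_{C^j(B_r^+)}\leq C(j,r,r')\sum_{k\leq N}\|w_k\|_{H^1(B_{r'}^+)}.$$
\end{lemma}

\begin{proof}
In each inequality below, the ball on the left is slightly smaller than the one on the right. Write $[w]=\|w\|_{L^2(B^+)}+\|w\|_{L^2(W\cap B)}$. Testing with $w_k$ times the square of a cutoff gives
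\begin{equation}\label{cacc}
\|w_k\|_{H^1}\lesssim[w_k]+[w_{k+1}].
\end{equation}

For small $a\in W$, set $\Delta_aw=w(a\,\cdot)-w$. There is $\alpha>0$ such that
\begin{equation}\label{gain}
[\Delta_aw]\lesssim|a|_E^\alpha\,\|w\|_{H^1}\quad\text{for all }w\in H^1.
\end{equation}
Indeed, localize $w$ and cut it smoothly at height $x\approx t$. The lower piece has $L^2$ norm at most $Ct^{1/2}\|w\|_{H^1}$. By H\"ormander's inequality, $\Delta_a$ of the upper piece has $L^2$ norm at most $C|a|_E^{\alpha_0}t^{-1}\|w\|_{H^1}$. Choose $t=|a|_E^{\alpha_0/2}$, and use $\|g\|_{L^2(W)}^2\lesssim\|g\|_{L^2}\|g\|_{H^1}$ for the trace.

Since $\Delta_a$ maps chains to chains, \eqref{cacc} and \eqref{gain} can be iterated:
$$\|\Delta_a^lw_k\|_{H^1}\lesssim|a|_E^{l\alpha}\sum_{i\leq l}\|w_{k+i}\|_{H^1}.$$
Fix $l>1/\alpha$ and let $a$ run over a one-parameter subgroup of $W$. Its action is generated by a right invariant field $Z$, which commutes with $\nabla$. The embedding $B^{l\alpha}_{2,\infty}\subset W^{1,2}$ along the flow of $Z$ yields $\|Zw_k\|_{H^1}\lesssim\sum_{i\leq l}\|w_{k+i}\|_{H^1}$, and the $Zw_k$ form a shorter chain. The fields $Z$ span all the $y$ directions. So by repeating the argument we bound any given number of $y$-derivatives of $w_0$ and $\partial_xw_0$ in $L^2$. The remaining derivatives are bounded by means of \eqref{split}, and we conclude by the Sobolev embedding.
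\end{proof}

\begin{lemma}\label{neumann}
If $w$ is harmonic in $B_2^+$ and smooth in its closure, then
$$\int_{B_1^+}x\,|\nabla^2w|^2\lesssim\int_{W\cap B_2}|\partial_xw|^2\,dy+\|w\|_{H^1(B_2^+)}^2.$$
\end{lemma}

\begin{proof}
Consider the Hilbert space of functions $g$ in $\{x>0\}$ with norm given by $\int|\nabla g|^2+\int_Wg^2$. If $f$ is the trace of such a function, let $Pf$ be its extension of least norm. The form $\int|\nabla Pf|^2$ is closed and densely defined in $L^2(W)$. Let $\Lambda\geq0$ be the associated self-adjoint operator. It is injective and homogeneous of degree one, and $\int\nabla Pf\cdot\nabla\vphi=\int_W\vphi\,\Lambda f$. We first show that
\begin{equation}\label{globalN}
\int_{x>0}x\,|\nabla^2Pf|^2\lesssim\|\Lambda f\|_2^2\quad\text{for $f$ in the domain of }\Lambda.
\end{equation}

Let $f_j$ be the spectral projection of $f$ on $[2^j,2^{j+1})$. The functions $P\Lambda^kf_0$ form a chain, and their $H^1$ norms in $\{0<x<2\}$ are at most $C(k)\|f_0\|_2$. Apply Lemma \ref{chain} in a family of unit half-balls with bounded overlap. For $t\leq1/4$ this gives
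$$\int_{t<x<2t}x\,|\nabla^2Pf_0|^2\lesssim t^2\|f_0\|_2^2.$$
For $t>1/4$, by interior estimates the same integral is at most $Ct^{-1}\int|\nabla Pf_0|^2\lesssim t^{-1}\|f_0\|_2^2$. By scaling,
$$\bigl\|x^{1/2}\nabla^2Pf_j\bigr\|_{L^2(2^{-k}<x<2^{1-k})}\lesssim2^{-|j-k|/2}\,\|\Lambda f_j\|_2.$$
Then \eqref{globalN} follows from Young's inequality and the orthogonality of the $\Lambda f_j$.

Now let $g=\mathbf 1_{W\cap B_{3/2}}(w-\partial_xw)$, $f=(1+\Lambda)^{-1}g$ and $w'=w-Pf$. Both $\|\Lambda f\|_2$ and $\|Pf\|_{H^1(B_2^+)}$ are at most $C\|g\|_2$. For test functions in $B_{3/2}$ we have $\int\nabla w'\cdot\nabla\vphi=-\int_Ww'\vphi$, so the functions $(-1)^kw'$ form a chain. It only remains to apply \eqref{globalN} to $Pf$ and Lemma \ref{chain} to $w'$.
\end{proof}

In the next two lemmas we assume that
\begin{equation}\label{wclass}
w\geq0\ \text{ is harmonic in }B_{10}^+,\qquad w(\exp\nu)\leq1.
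\end{equation}

\begin{lemma}\label{trace}
For each $I$ there is $k$ such that
\begin{equation}\label{distr}
\Bigl|\int X^Iw(y,x)\,\vphi(y)\,dy\Bigr|\leq C(I)\,\|\vphi\|_{C^k}\quad\text{for }0<x<1,\ \vphi\in C_c^\infty(W\cap B_8).
\end{equation}
In particular, the distribution
$$m=-\lim_{x\to0}\partial_xw(\cdot,x)$$
exists in $W\cap B_8$. If $m=0$ in $W\cap B_4$, then $w$ is smooth up to $W\cap B_3$ and $\|w\|_{C^2(B_2^+)}\lesssim1$.
\end{lemma}

\begin{proof}
By Harnack's inequality along the $x$-lines, $w\lesssim x^{-N}$ for some $N$. Suppose that $w(\cdot,x)=O(x^{-N})$ in the dual of $C^k$. Integrating $\partial_x^2w=-\mathcal A(x)w$ twice from $x=1$, we find that $w(\cdot,x)=O(1+x^{1-N})$ in the dual of $C^{k+2}$. After finitely many steps $w(\cdot,x)$ is bounded as a distribution. By the equation, so are all its $x$-derivatives. This proves \eqref{distr}.

Let $\zeta\geq0$ be a smooth approximation of the identity on $W$, and put
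\begin{equation}\label{moll}
w^\zeta(p)=\int_W\zeta(a)\,w(ap)\,da.
\end{equation}
This function is harmonic, and it is smooth up to $W$ by \eqref{distr}. On $W$, $-\partial_xw^\zeta$ is the corresponding mollification of $m$.

Suppose that $m=0$ in $W\cap B_4$. Lemma \ref{chain}, Caccioppoli's inequality and the interior estimates, applied in small balls, give
$$\sup_{B_r^+}w^\zeta\lesssim(r'-r)^{-(n+1)/2}\|w^\zeta\|_{L^2(B_{r'}^+)}\quad\text{for }r<r'\leq7/2.$$
By the usual absorption argument, $L^2$ can be replaced by $L^t$ for any $t>0$, with another power of $r'-r$. Since $w^\zeta\lesssim x^{-N}$ uniformly in $\zeta$, taking $t<1/N$ shows that the $w^\zeta$ are uniformly bounded. By Lemma \ref{chain} so are their derivatives, and we pass to the limit.
\end{proof}

\begin{lemma}\label{visc}
Let $w_*:B_9\to[0,\infty]$ be lower semicontinuous, equal to $w$ where $x>0$ and to $\infty$ where $x<0$. Suppose that $\partial_x\vphi(z)\leq0$ whenever $\vphi$ is smooth, $w_*-\vphi$ has a finite local minimum at $z\in W$, and $\LL\vphi(z)>0$. Then $m\geq0$. If $m=0$ in $W\cap B_4$, then $w_*=w$ on $W\cap B_2$.
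\end{lemma}

\begin{proof}
We work near a point of $W\cap B_8$, which we move to the origin by a left translation. Let $\psi=|y|_E^2+x+Kx^2-r^2$, with $K$ so large that $\LL\psi>0$ near the origin, and with $r$ small. Note that $\partial_x\psi=1$ on $W$. Consider the lens $O=\{x>0,\ \psi<0\}$ and its cap $S=\partial O\cap\{\psi=0\}$.

For $g$ smooth, let $Hg$ minimize $\int_O|\nabla\cdot|^2$ among the functions equal to $g$ on $S$ in the $H^1$ sense. By Lemma \ref{chain}, $Hg$ is smooth in $\overline O\setminus S$, with $\partial_xHg=0$ on $W$. By the weak maximum principle, $|Hg-g|\leq C(g)|\psi|$, so $Hg$ is continuous in $\overline O$. Hence, by the maximum principle again, $Hg(p)=\int_Sg\,d\lambda_p$ for some probability measures $\lambda_p$.

For $p\in O$ we have $\lambda_p(S\cap W)=0$. Indeed, $S\cap W$ is a smooth compact manifold of codimension two. So there are smooth $g\geq0$ equal to $1$ on it with arbitrarily small Euclidean $W^{1,2}$ norm, and $Hg(p)\leq C(p)\|g\|_{H^1(O)}$.

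If $g\leq w_*$ on $S$, then $Hg\leq w_*$ in $\overline O$. Otherwise, for small $t>0$, the function $w_*-(Hg+t\psi)$ would have a negative minimum in $\overline O\setminus S$. This is impossible in $O$ because $\LL(Hg+t\psi)>0$. It is impossible on $W$ by hypothesis, because $\partial_x(Hg+t\psi)=t$ there. By lower semicontinuity we deduce that
$$w(p)\geq\int_{S\setminus W}w\,d\lambda_p\quad\text{for }p\in O.$$

The same holds for $w(a\,\cdot)$ if $a\in W$ is small. Averaging, we get $w^\zeta\geq Hw^\zeta$, with $w^\zeta$ as in \eqref{moll}. If $\partial_xw^\zeta(0)>0$, then for small $r$ we have $\partial_xw^\zeta>0$ on $\overline O\cap W$, and the maximum principle gives $w^\zeta\leq Hw^\zeta$. Thus $w^\zeta=Hw^\zeta$ and $\partial_xw^\zeta(0)=0$, a contradiction. So the mollifications of $m$ are non-negative, and $m\geq0$.

Suppose now that $m=0$ in $W\cap B_4$. On $W\cap B_2$ we have $w_*\leq w$ by semicontinuity. Assume that $w_*(z)<w(z)$ at some point $z$ of this set. On a small cylinder $\{|y-z|_E\leq r,\ 0\leq x\leq r'\}$ consider
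$$\vphi=w-K|y-z|_E^2+x+K'x^2.$$
Choose $K$ with $Kr^2>1+\sup w$, then $K'$ so that $\LL\vphi>0$, and then $r'$ with $r'+K'r'^2<\min(1,w(z)-w_*(z))$. The minimum of $w_*-\vphi$ in the cylinder is attained at a point with $x=0$ and $|y-z|_E<r$. There $\partial_x\vphi=1$, which contradicts the hypothesis.
\end{proof}

\section{The Main Lemma}\label{sec4}

Let $U\geq0$ be continuous and $\lambda,\varrho>0$. We denote by $\ZZ_{\lambda,\varrho}(U)$ the set of zeros $z$ of $U$ such that
$$\min_{\overline{B_1}}\,\bigl(U_{z,r}-\lambda\ell_\nu\bigr)\leq-\varrho\quad\text{for all unit vectors $\nu$ and all }0<r\leq\varrho.$$
So near these zeros no linear function of slope $\lambda$ fits below $U$. This set increases with $\lambda$.

\begin{mlemma}\label{main}
Let $0<\eta<1/10$, $C_0\geq1$ and $K_0,K_1,\ldots>0$ be given. There is $\ve>0$, and for every $\varrho>0$ there is $\delta>0$, with the following property. Let $U\geq0$ be subharmonic and $C_0$-Lipschitz in an open set containing $B_{1/\ve}$, and smooth in $\{U>0\}$. Let $\ZZ\subset\ZZ_{1+\ve^2,\varrho}(U)$ be a Borel set, $\sigma$ a measure, and $e\in V_1$ a unit vector. Suppose that, in $B_{1/\ve}$:
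\begin{itemize}
\item[(a)] $\LL U\leq\sigma$ outside $\ZZ$;
\item[(b)] $|X^I\LL U(p)|\leq K_{|I|}\,r^{-n-1-|I|}\,\sigma(B(p,r))$ for all $I$ and $0<r\leq U(p)/(8C_0)$;
\item[(c)] $\sigma(B_{1/\ve})\leq\delta^2$, and $|U-\ell_e|\leq\delta^2$ where $\ell_e\geq0$.
\end{itemize}
Then there is $z\in\ZZ$ such that
\begin{equation}\label{cone}
U(zq)\geq\ell_e(q)-2\eta|q|\quad\text{for }|q|\leq\ve.
\end{equation}
\end{mlemma}

Until the end of Section \ref{sec9}, implicit constants may depend on $C_0$ and the $K_j$. There will be an auxiliary small parameter $s$, chosen after $\eta$ and before $\ve$. Dependence on $s$ is always displayed.

We call a continuous function $v$ a \emph{$\lambda$-supersolution} if $|\nabla\vphi(p)|\leq\lambda$ whenever $\vphi$ is smooth, $v-\vphi$ has a local minimum at $p$, and $\LL\vphi(p)>0$.

\begin{lemma}\label{super}
Let $U_j\geq0$ be continuous subharmonic functions converging locally uniformly to $v$ in an open set $O$. Suppose that $\LL U_j\bigl(K\setminus\ZZ_{\lambda,\varrho}(U_j)\bigr)\to0$ for each compact $K\subset O$. Then $v$ is a $\lambda$-supersolution in $O$.
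\end{lemma}

\begin{proof}
Let $\vphi$ and $p$ be as in the definition. Then $v$ is not harmonic near $p$, so $p\in\supp\LL v$. Hence $p$ is a limit of points of $\ZZ_{\lambda,\varrho}(U_j)$. It follows that $v(p)=0$ and that $\min_{\overline{B_1}}(v_{p,r}-\lambda\ell_\nu)\leq-\varrho$ for all $\nu$ and all small $r$. If $\nabla\vphi(p)=\lambda'\nu$ with $\lambda'>\lambda$ and $|\nu|=1$, then, as $r\to0$,
$$v_{p,r}\geq\max\bigl(0,\lambda'\ell_\nu-o(1)\bigr)\geq\lambda\ell_\nu-o(1)\quad\text{in }\overline{B_1}.$$
This is a contradiction.
\end{proof}

\section{Flat functions and their successors}\label{sec5}

Let $\nu$ be a unit vector with $|\nu-e|\leq1/5$. We say that a function $U\geq0$ in $B_{10}$ is \emph{$\ve$-flat with normal $\nu$} if:
\begin{itemize}
\item[(F1)] $U\geq\ell_\nu$ in $B_{10}$ and $U(\exp\nu)\leq1+\ve$;
\item[(F2)] $U$ is smooth in $B_{10}^+$, and $|X^I\LL U(p)|\leq K_{|I|}\,\ve^2\bigl(d(p,\partial B_{10}^+)/(8C_0)\bigr)^{-n-1-|I|}$ there, for all $I$;
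\item[(F3)] $|U-v|\leq\ve^2$ in $B_9$ for some $(1+\ve^2)$-supersolution $v$ in $B_9$.
\end{itemize}
Note that we ask for no upper bound on the side $\ell_\nu<0$. By (F1), (F2), Harnack's inequality and the interior estimates,
\begin{equation}\label{close}
\|U-\ell_\nu\|_{C^k(K)}\leq C(k,K)\,\ve\quad\text{for every compact }K\subset B_{10}^+.
\end{equation}
So if $U_j$ is $\ve_j$-flat with normal $\nu_j$ and $\ve_j\to0$, then along a subsequence $\nu_j\to\nu$ and
$$w_j=(U_j-\ell_{\nu_j})/\ve_j\longrightarrow w\quad\text{in }C^\infty_{loc}(B_{10}^+),$$
where $w$ satisfies \eqref{wclass}. We call $(\nu,w)$ a \emph{linearization} of the sequence.

Let $\theta\in(0,1/20)$ and $C_1$ be the constants fixed in the next lemma. A \emph{successor} of an $\ve$-flat function $U$ is a pair $(z',\nu')$, with $z'\in\exp(\R e)$ and $|\nu'|=1$, such that
$$|z'|+|\nu'-\nu|\leq C_1\ve\quad\text{and}\quad U_{z',\theta}\ \text{ satisfies (F1) with normal }\nu'.$$

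\begin{lemma}\label{succ}
There are $\theta$ and $C_1$ such that the following holds. For every linearization $(\nu,w)$, the distribution $m$ of Lemma \ref{trace} is a non-negative measure. If no $U_j$ has a successor, then $m(W\cap B_4)>0$.
\end{lemma}

\begin{proof}
Let $w_*(p)=\liminf_{j\to\infty,\,q\to p}w_j(q)$. This function is non-negative and lower semicontinuous. It equals $w$ where $x>0$, and it equals $\infty$ where $x<0$ because $U_j\geq0$. It does not change if $U_j$ is replaced by the function $v_j$ of (F3).

Let $\vphi$ and $z$ be as in Lemma \ref{visc}. We may assume that the minimum is strict. Then, along a subsequence, $v_j-(\ell_{\nu_j}+\ve_j\vphi)$ has local minima at points $p_j\to z$. Therefore
$$1+\ve_j\,\nu_j\cdot\nabla\vphi(p_j)\leq|\nu_j+\ve_j\nabla\vphi(p_j)|\leq1+\ve_j^2,$$
and so $\partial_x\vphi(z)\leq0$. By Lemma \ref{visc}, $m\geq0$.

Suppose that $m(W\cap B_4)=0$. By Lemmas \ref{trace} and \ref{visc}, in $B_2\cap\{x\geq0\}$ we have $w_*=w$ and $\|w\|_{C^2}\lesssim1$. Also, $b=\nabla w(0)$ is orthogonal to $\nu$. By Taylor's formula,
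$$|w-w(0)-\ell_b|\leq C_2\theta^2\quad\text{in }B_{12\theta}\cap\{x\geq0\},$$
with $C_2$ independent of $w$ and of the small number $\theta$. Fix $\theta\leq1/(4C_2)$.

Since $|\nu_j+\ve_jb|=1+o(\ve_j)$, there is a unit vector $\nu_j'=\nu_j+\ve_jb+o(\ve_j)$. Put
$$\ell_j'=\ell_{\nu_j'}+\ve_j\bigl(w(0)-2C_2\theta^2\bigr).$$
By the definition of $w_*$, for large $j$ we have $U_j\geq\ell_j'$ in $B_{11\theta}$. Let $z_j'$ be the zero of $\ell_j'$ on $\exp(\R e)$, so that $|z_j'|+|\nu_j'-\nu_j|\lesssim\ve_j$. At the point $z_j'\exp(\theta\nu_j')$,
$$U_j-\ell_j'\leq(3C_2\theta^2+o(1))\,\ve_j\leq\theta\ve_j.$$
So $(z_j',\nu_j')$ is a successor of $U_j$, provided $C_1$ is large enough.
\end{proof}

\section{The flux of a flat function}\label{sec6}

For a smooth positive function $U$, we write
$$\Phi=|\nabla U|^2,\qquad\beta=\sum_{2\leq|I|\leq\kappa+1}U^{|I|-1}|X^IU|.$$

\begin{lemma}\label{ident}
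In the region where $U>0$ and $1/2<|\nabla U|<2$, we have
\begin{equation}\label{eqY}
\nabla U\cdot\nabla\Phi=\dv Y+R,\qquad|R|\lesssim\frac{\beta^2}U+U|\nabla\LL U|.
\end{equation}
Here $Y$ is a finite sum, whose form depends only on $\G$ and $\LL$, of vector fields
\begin{equation}\label{form}
U^{|I|+k-2}\,b(\nabla U)\,(X^IU)\,T,\qquad T\in V_k,\quad2\leq|I|\leq\kappa+1,
\end{equation}
with $b$ smooth away from the origin.
\end{lemma}

\begin{proof}
Write $f\sim g$ if $f-g=\dv Y+R$ with $Y$ and $R$ of the stated kinds. The field $U\nabla\Phi$ is of this kind, so $\nabla U\cdot\nabla\Phi\sim-U\LL\Phi$. Set $U_i=X_iU$ and $T_{ji}=[X_j,X_i]$. Since
$$\LL U_i=X_i\LL U+\sum_j\bigl(X_jT_{ji}U+T_{ji}U_j\bigr),$$
we have
$$\tfrac12\,U\LL\Phi\sim\sum_{i,j}UU_i\,X_jT_{ji}U+\sum_{i,j}UU_i\,T_{ji}U_j.$$
Subtracting $\sum X_j(UU_iT_{ji}U)$ shows that the first sum is equivalent to $-\sum U_jU_iT_{ji}U$. This vanishes by antisymmetry.

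For the second sum it suffices to prove that
\begin{equation}\label{induct}
U^{k-1}b(\nabla U)\,TU_j\sim0\quad\text{for all $b$ and all }T\in V_k,\ k\geq2.
\end{equation}
We argue by downward induction on $k$, the case $k>\kappa$ being trivial. Let $\psi_l=U^kb(\nabla U)U_l/(k\Phi)$. Then
$$X_l(\psi_l\,TU_j)-T(\psi_l\,X_lU_j)=X_l\psi_l\;TU_j-T\psi_l\;X_lU_j+\psi_l\,[X_l,T]U_j.$$
The left side is the divergence of a sum of fields \eqref{form}. The last term is equivalent to $0$ by induction. Since $k\geq2$ we have $|T\psi_l|\lesssim\beta$, so the middle term is $O(\beta^2/U)$. Finally, $\sum_lX_l\psi_l=U^{k-1}(b(\nabla U)+O(\beta))$ and $|TU_j|\lesssim\beta U^{-k}$. Summing over $l$ gives \eqref{induct}.
\end{proof}

From now on vector fields act on functions as derivations. We define
$$V=(1-\Phi)\nabla U+Y.$$
By \eqref{eqY}, for any constant $c$,
\begin{align}
\dv V&=(1-\Phi)\LL U-R,\label{divV}\\
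Y\Phi&=\dv\Bigl((\Phi-c)Y-\tfrac12(\Phi-c)^2\nabla U\Bigr)+(\Phi-c)R+\tfrac12(\Phi-c)^2\LL U.\label{divq}
\end{align}
Also, $|Y\Phi|\lesssim\beta^2/U$, and $|Yg|\lesssim\beta\,|\mathsf Dg|$ for every smooth $g$. Here $|\mathsf Dg|=\sum_kU^{k-1}\sum_T|Tg|$, where $T$ runs over a basis of $V_k$.

Fix a smooth function $\gamma$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, with $\gamma'>0$ on $(1,2)$. Fix also $\vphi_1\in C_c^\infty(B_5)$ with $\mathbf 1_{B_4}\leq\vphi_1\leq1$. A pair $(\vphi,g)$ is called \emph{normalized} if $0\leq\vphi\in C_c^\infty(B_7)$, $g$ is smooth and positive, and on $\supp\vphi$ the derivatives of each order $k\geq0$ of $\vphi$, $g$ and $1/g$ are bounded by prescribed constants. In the application these constants depend only on $k$, $\theta$ and the group.

\begin{lemma}\label{flux}
There are $c_0,C>0$ such that the following holds if $s$ is small and $\ve\leq\ve(s)$. Let $U$ be $\ve$-flat with normal $\nu$, let $(\vphi,g)$ be normalized, and let $\Xi=\gamma(U/(sg))$. Then
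\begin{gather}
\int_{\ell_\nu>s^2}\vphi\,V\Xi\geq-Cs\,\ve,\label{flux1}\\
\Bigl|\int_{\ell_\nu>s^2}\vphi\,(\nabla U-e)\cdot\nabla\Xi-(1-\nu\cdot e)\int_W\vphi\,dy\Bigr|\leq Cs.\label{flux2}
\end{gather}
If $U$ has no successor and $\vphi=\vphi_1$, then the integral in \eqref{flux1} is at least $(c_0-Cs)\ve$.
\end{lemma}

\begin{proof}
Let $(\nu,w)$ be a linearization of a sequence $U_j$. By \eqref{form}, the corresponding fields $V/\ve_j$ converge locally uniformly in $B_{10}^+$ to
$$V^w=-2(\partial_xw)\,\partial_x+Y^w,$$
where $Y^w$ is a sum of bounded multiples of fields $x^l(X^Iw)\,T$ with $l\geq1$. Put $\Xi_0=\gamma(x/(sg))$. We claim that
\begin{equation}\label{linflux}
\int\vphi\,V^w\Xi_0=2\int\vphi\,dm+O(s).
\end{equation}

Indeed, each function $\vphi\,T\Xi_0$ is supported where $x\approx s$, and all its $y$-derivatives are $O(1/s)$. So by \eqref{distr} the contribution of $Y^w$ is $O(s)$. For the same reason, replacing $\partial_xw(\cdot,x)$ by $-m$ causes an error $O(s)$. Finally,
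\begin{equation}\label{vert}
\int_0^\infty\vphi\,\partial_x\Xi_0\,dx=\vphi(y,0)+\int_0^\infty(1-\Xi_0)\,\partial_x\vphi\,dx,
\end{equation}
and the last integral is $O(s)$ in every $C^k$ norm. This proves \eqref{linflux}, with a constant independent of $(\nu,w)$.

By \eqref{linflux} with $g=1$, the number $\int\vphi_1\,dm$ is a uniform limit of continuous functions of $(\nu,w)$. So it is continuous. By a diagonal argument, the linearizations of sequences without successors form a compact set. By Lemma \ref{succ}, on this set $2\int\vphi_1\,dm$ is bounded below by some $c_0>0$.

For fixed $s$, the integral in \eqref{flux1} for $U_j$, divided by $\ve_j$, differs from the left side of \eqref{linflux} by $o(1)$, uniformly over normalized pairs. So both statements about this integral follow by contradiction.

By \eqref{close}, the first integral in \eqref{flux2} is $\int\vphi\,(\nu-e)\cdot\nabla\Xi_0+O(C_s\ve)$. The part of $\nu-e$ orthogonal to $\nu$ annihilates $x$, so it contributes $O(s)$. The remaining part is $(1-\nu\cdot e)\partial_x$, and we use \eqref{vert}.
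\end{proof}

\section{Good and bad lines}\label{sec7}

In Sections \ref{sec7}--\ref{sec9}, $U$ is as in the Main Lemma. The notation $W$, $\pi$, $y$, $x$ now refers to the direction $e$. We call $y\exp(\R e)$ the \emph{line} of $y\in W$.

\subsection{The stopping conditions}
A triple $(z,r,\nu)$, with $r\leq\ve$ and $|\nu-e|\leq1/5$, is \emph{flat} if $U_{z,r}$ satisfies (F1) with normal $\nu$ and $\sigma(B(z,10r))\leq\delta r^n$. We choose $\delta\leq\ve^{n+1}$ so small that $U_{z,r}$ is $\ve$-flat for every flat triple. This is possible: (F2) follows from (b), and (F3) follows from (a), Lemma \ref{super} and the Arzel\`a-Ascoli theorem, once $\delta\leq\delta(\ve,\varrho)$.

Let $r_k=\theta^k\ve$. For each $y\in W\cap B_{1/(2\ve)}$ we construct flat triples $(z_k,r_k,\nu_k)$ with $z_k$ on the line of $y$. By (c), we can start with $z_0=y\exp(\delta^2e)$ and $\nu_0=e$. We stop at step $k$ if one of the following occurs:
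\begin{itemize}
\item[(S1)] $U_{z_k,r_k}$ has no successor;
\item[(S2)] $|\nu_k-e|>\eta$;
\item[(S3)] $\sigma(B(z_k,10r_k))>\delta\,r_{k+1}^n$.
\end{itemize}
Otherwise any successor gives a flat triple $(z_{k+1},r_{k+1},\nu_{k+1})$, and we go on.

If we stop at step $k$, we say that $y$ is \emph{bad}, and we set $z(y)=z_k$ and $\rho(y)=r_k$. If we never stop, $y$ is \emph{good}, and we set $z(y)=\lim z_k$ and $\rho(y)=0$. In both cases, for all the steps $k$ that are reached,
\begin{equation}\label{drift}
d(z(y),z_k)\leq2C_1\ve\,r_k,\qquad\text{and in particular}\quad|x(z(y))|\lesssim\ve^2.
\end{equation}
No measurability in $y$ will be needed.

\begin{lemma}\label{approx}
Let $A\geq10$ and $\ve\leq\ve(A)$. Let $y\in W\cap B_A$, $z=z(y)$, and let $r>0$ satisfy $\rho(y)/A\leq r\leq A$. Then there is a unit vector $\nu$, with $|\nu-e|\leq1/5$, such that
\begin{equation}\label{eqapprox}
\|U_{z,r}-\ell_\nu\|_{C^{\kappa+1}(B_A\cap\{\ell_\nu>1/A\})}+r^{-n}\sigma(B(z,Ar))\leq C_A\ve.
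\end{equation}
Moreover, $U_{z,r}\lesssim1/A$ on $B_{A/2}\cap\{\ell_\nu=0\}$.
\end{lemma}

\begin{proof}
If $Ar\leq\ve$, take the smallest $r_k\geq Ar$. The step $k$ is reached because $Ar\geq\rho(y)$, and we use \eqref{close} and \eqref{drift}. If $Ar>\ve$, take $\nu=e$ and use (b), (c), \eqref{drift} and the interior estimates. The last assertion follows because $U$ is Lipschitz.
\end{proof}

\subsection{The region above the stopping points}
Fix $0<h_0<\ve$. No estimate below depends on $h_0$. Put
$$h(p)=\max\Bigl(h_0,\ \sup_y\bigl(\rho(y)-\tfrac1{100}\,d(p,z(y))\bigr)\Bigr).$$
This function is $\frac1{100}$-Lipschitz, $h\leq\ve$, and $h(z(y))\geq\rho(y)$.

For $p$ on the line of $y$, define $\tau(p)$ by $p=z(y)\exp(\tau(p)e)$. To discard whatever lies below the stopping points, we set
$$\wh U=U\,\mathbf 1_{\{\tau>0\}}.$$

\begin{lemma}\label{side}
In Lemma \ref{approx}, suppose also that $r\geq h(z)/A$. Then $\nu$ can be chosen so that $\ell=\ell_\nu(z^{-1}\cdot)$ has the following additional properties.
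\begin{itemize}
\item[(i)] $|\ell(z(y'))|\leq r/A$ whenever the line of $y'$ meets $B(z,10r)$.
\item[(ii)] In $B(z,10r)$ we have $|\wh U-\max(\ell,0)|\leq r/A$, and $\wh U=U$ where $\ell>r/A$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $A\ll A_1\ll A_2$, and let $\nu$ be given by Lemma \ref{approx} with the parameter $A_2$. The line of $y'$ crosses $\{\ell=0\}$ at a point $p'\in B(z,23r)$, and $U(p')\lesssim r/A_2$. Let $t=|\tau(p')|$. We claim that $t\leq r/A_1$.

Suppose not. Then $\rho(y')\leq h(z(y'))\lesssim A_1^2t$, and $t\lesssim A$ by \eqref{drift}. So Lemma \ref{approx} applies to $y'$ at scale $t$ with the parameter $A_2$, and it gives
$$U(z(y'))\lesssim t/A_2,\qquad U\bigl(z(y')\exp(te)\bigr)\geq t/2.$$
If $\tau(p')>0$, the second inequality contradicts $U(p')\lesssim r/A_2$. If $\tau(p')<0$, then $z(y')=p'\exp(te)$. In this case we use Lemma \ref{approx} for $y$, at scale $r$ if $t\leq100r$ and at scale $t$ otherwise. It gives $U(z(y'))\geq t/2$, which contradicts the first inequality. This proves the claim, and hence (i).

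Let $p\in B(z,10r)$ be on the line of $y'$. If $\ell(p)>r/A_1$, then $\tau(p)>0$ by the claim, and we use \eqref{eqapprox}. Otherwise, either $\wh U(p)=0$ or $d(p,p')\leq2r/A_1$. In both cases $\wh U(p)\lesssim r/A_1$, and (ii) follows.
\end{proof}

Choose balls $\Delta_i=B(p_i,h(p_i))$ such that the $\frac12\Delta_i$ cover $\G$ and the $\frac1{10}\Delta_i$ are disjoint. Let $(\psi_i)$ be a subordinate partition of unity, with $\psi_i\geq0$ and $|X^I\psi_i|\leq C(I)\,h(p_i)^{-|I|}$. Then $\wt h=\sum_ih(p_i)\psi_i$ is comparable to $h$, and $|X^I\wt h|\leq C(I)\,h^{1-|I|}$. Fix $\vphi_0\in C_c^\infty(B_2)$ with $\mathbf 1_{B_1}\leq\vphi_0\leq1$, and put
$$\Xi=\gamma\bigl(\wh U/(s\wt h)\bigr),\qquad\chi=\vphi_0\,\Xi.$$

Let $p\in B_3$ satisfy $\wh U(p)\geq s\wt h(p)/2$, and let $y=\pi(p)$. Apply Lemma \ref{side} with $r=\max(\tau(p),h(z(y)))$ and $A\gg1/s$. Then $\ell(p)\gtrsim sr$, and we obtain
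\begin{equation}\label{point}
\begin{gathered}
\tau(p)/2\leq U(p)\leq2\tau(p),\qquad\wh U=U\ \text{ in }B(p,\tau(p)/2),\\
\beta(p)+|\Phi(p)-1|\leq C_s\ve.
\end{gathered}
\end{equation}
In particular, $\chi$ is smooth. From (b) and Fubini, using that $U$ is Lipschitz, we also get
\begin{equation}\label{error}
\int\chi\,\bigl(|\LL U|+U|\nabla\LL U|\bigr)\lesssim\delta^2.
\end{equation}

\subsection{The packing condition}
Let $J$ be the set of indices $i$ such that $\Delta_i$ meets $B_2\cap\supp\nabla\Xi$.

\begin{lemma}\label{pack}
We have $\sum_{i\in J}h(p_i)^n\lesssim1$ and $\int|\mathsf D\chi|\leq C_s$. For each $i\in J$ there is a flat triple $(z_k,r_k,\nu_k)$ from the construction above with $\Delta_i\subset B(z_k,3r_k)$ and $r_k\approx h(p_i)$.
\end{lemma}

\begin{proof}
The ball $\Delta_i$ contains a point $p\in B_2$ with $s\wt h(p)\leq\wh U(p)\leq2s\wt h(p)$. By \eqref{point}, $z=z(\pi(p))$ is within distance $Csh(p)$ of $p$. Thus $h(z)\approx h(p_i)$ and $\Delta_i\subset B(z,\frac52h(z))$. The triple on the line of $p$ with the smallest $r_k\geq h(z)$ has the required properties.

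By Lemma \ref{side}(i) with $r=h(z)$, if the line of $y'$ meets $\Delta_i$, then $z(y')\in B(z,8h(z))$. Hence $h(p_i)\approx h(z(y'))$ and $d(p_i,z(y'))\lesssim h(z(y'))$. So each line meets a bounded number of the balls $\Delta_i$, $i\in J$. Therefore
$$\sum_{i\in J}h(p_i)^n\approx\sum_{i\in J}|\pi(\Delta_i)|\lesssim1.$$
The bound for $\int|\mathsf D\chi|$ follows, since $|\mathsf D\Xi|\leq C_s/h(p_i)$ in $\Delta_i\cap B_2$.
\end{proof}

\section{The square function estimate}\label{sec8}

\begin{lemma}\label{square}
If $\ve\leq\ve(s)$, then
$$\mathcal S:=\int\chi\,\frac{\beta^2}U\leq C_s\,\ve^2.$$
\end{lemma}

Note that $\mathcal S<\infty$ because $h\geq h_0$. By \eqref{divq} with $c=1$, together with \eqref{point}, \eqref{error} and Lemma \ref{pack},
\begin{equation}\label{upper}
\int\chi\,Y\Phi\leq C_s\,(\ve^2+\ve\,\mathcal S).
\end{equation}
Our task is to bound the left side from below, although $Y\Phi$ has no sign. To this end we split it into boxes which span many scales.

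Let $a>0$ be a small constant, to be fixed independently of $s$ and $\ve$. Take $0\leq\phi\in C_c^\infty(B_1)$, positive on $\overline{B_{1/2}}$, with $\int\phi=1$. For $z\in\G$ and $r>0$, define
\begin{align*}
\xi_{z,r}(q)&=\phi\bigl(D_{1/r}(z^{-1}q)\bigr)\Bigl[\gamma\bigl(\wh U(q)/(ar)\bigr)-\gamma\bigl(\wh U(q)/r\bigr)\Bigr],\\
G_{z,r}&=B(z,r/100)\cap\{8ar\leq\wh U\leq r/100\},\\
P_{z,r}&=B(z,20r)\cap\{ar/8\leq U\leq20r\}.
\end{align*}

\begin{claim}\label{box}
There are $c,C>0$, independent of $a$ and $s$, such that if $\chi\,\xi_{z,r}\not\equiv0$, then
\begin{align*}
\int\chi\,\xi_{z,r}\,Y\Phi&\geq c\int_{G_{z,r}}\chi\,\frac{\beta^2}U-C\int_{P_{z,r}}\Bigl(\frac Ur+\mathbf 1_{\{U\leq2ar\}}\Bigr)\chi\,\frac{\beta^2}U\\
&\quad-C_{a,s}\Bigl(\ve^2\int_{P_{z,r}}|\nabla\chi|+\sigma(P_{z,r})\Bigr).
\end{align*}
\end{claim}

\begin{proof}
Take $q$ with $\chi(q)\xi_{z,r}(q)\neq0$, and let $z'=z(\pi(q))$. By \eqref{point}, $d(q,z')\leq4r$ and $h(z')\lesssim r/s$. Also $r\lesssim1/a$. So Lemma \ref{side} applies to $z'$ and $r$, with some $A=A(a,s)\gg1/a$. We rescale so that $z'=0$ and $r=1$; then $z\in B_5$.

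Write $\ell=\ell_\nu$, $\xi=\xi_{z,r}$, $\phi_z=\phi(z^{-1}\cdot)$, $G=G_{z,r}$ and $H_t=\{\ell>t\}$. The set $O=B_{10}\cap H_{a/4}$ is contained in $P_{z,r}$, and
\begin{equation}\label{inO}
\wh U=U\ \text{ in }O,\qquad\|U-\ell\|_{C^{\kappa+1}(O)}+\sigma(O)\leq C_A\ve.
\end{equation}
Further, $\xi$ is smooth and supported in $B_6\cap H_{a/2}$. Put
$$\mathsf E=\int_{B_9\cap H_{a/2}}\bigl(U+\mathbf 1_{\{U\leq2a\}}\bigr)\frac{\beta^2}U.$$
We will first prove the unweighted inequality
\begin{equation}\label{unweighted}
\int\xi\,Y\Phi\geq c\int_G\frac{\beta^2}U-C\,\mathsf E-C_a\,\sigma(O).
\end{equation}

Apply \eqref{hardy} twice in the half-space $H_{a/2}$. We find an affine function $\ell'$ such that $w=U-\ell'$ satisfies
\begin{equation}\label{wH1}
\int_{B_7\cap H_{a/2}}\bigl(w^2+|\nabla w|^2\bigr)\lesssim\int_{B_9\cap H_{a/2}}\beta^2\leq\mathsf E.
\end{equation}
By \eqref{inO} and \eqref{wH1}, $|\nabla\ell'-\nu|\leq C_A\ve$. Hence, in $O$,
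\begin{equation}\label{Psi}
\Psi:=\Phi-|\nabla\ell'|^2=2\,\nu\cdot\nabla w+O(C_A\ve\,|\nabla w|).
\end{equation}

Now multiply \eqref{divq}, with the constant $|\nabla\ell'|^2$, by $\xi$ and integrate by parts. By (b) and the bound $|\Psi|\leq C_A\ve$, the last two terms contribute at most $\mathsf E+\sigma(O)$ if $\ve$ is small. The terms where the derivative of $\xi$ falls on $\phi_z$ or on $\gamma(U)$ are bounded by $C\int_{B_6\cap H_{a/2}}(\Psi^2+\beta^2)\lesssim\mathsf E$. What is left is
$$\frac1a\int_O\phi_z\,\gamma'(U/a)\Bigl(\tfrac12\Psi^2\Phi-\Psi\,YU\Bigr)\geq\frac1a\int_O\phi_z\,\gamma'(U/a)\Bigl(\tfrac14\Psi^2-C\beta^2\Bigr).$$
Using \eqref{wH1} and \eqref{Psi}, we arrive at
\begin{equation}\label{bottom}
\int\xi\,Y\Phi\geq\frac1{2a}\int_O\phi_z\,\gamma'(U/a)\,(\nu\cdot\nabla w)^2-C\,\mathsf E-\sigma(O).
\end{equation}
This gives \eqref{unweighted} if $G=\varnothing$.

Suppose that $G\neq\varnothing$. Then, for each $t\in(4a/3,5a/3)$, there is a point $z_t\in\{\ell=t\}$ with $d(z,z_t)\leq1/25$. Subtract from $w$ the potential of a smooth cutoff of $\LL U$. By (b), we obtain a function $w'$ which is harmonic in $B_8\cap H_a$, with $\|w-w'\|_{C^{\kappa+1}}\leq C_a\sigma(O)$ there. By the interior estimates for $w'$ modulo affine functions,
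$$\int_G\frac{\beta^2}U\lesssim\int_{B(z_t,1/8)\cap H_t}(\ell-t)\,|\nabla^2w'|^2+C_a\sigma(O).$$
Here we used that $\sigma(O)\leq1$. Lemma \ref{neumann} in the half-ball $B(z_t,1/4)\cap H_t$ and \eqref{wH1} then give
$$\int_G\frac{\beta^2}U\lesssim\int_{B(z,1/2)\cap\{\ell=t\}}(\nu\cdot\nabla w)^2+\mathsf E+C_a\sigma(O).$$
On these slices $\phi_z\gamma'(U/a)\gtrsim1$. Averaging in $t$ and using \eqref{bottom}, we get \eqref{unweighted}.

Finally we insert the weight $\chi$. By \eqref{poinc}, there is a constant $\bar\chi\in[0,1]$ such that
$$\int_{B_9\cap H_{a/2}}|\chi-\bar\chi|\leq C_a\int_O|\nabla\chi|.$$
All the integrands in \eqref{unweighted}, including the one in $\mathsf E$, are supported in $B_9\cap H_{a/2}$ and bounded by $C_A\ve^2$. Multiplying \eqref{unweighted} by $\bar\chi$ and then replacing $\bar\chi$ by $\chi$ proves the claim.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{square}]
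We integrate the inequality of Claim \ref{box} against $r^{-n-2}\,dz\,dr$, over the pairs $(z,r)$ with $\chi\,\xi_{z,r}\not\equiv0$. For the other pairs, its first two integrals vanish. At every point of $\supp\chi$,
$$\iint\xi_{z,r}\,\frac{dz\,dr}{r^{n+2}}=\log\frac1a,\qquad\iint\mathbf 1_{G_{z,r}}\,\frac{dz\,dr}{r^{n+2}}\approx\log\frac1a,$$
whereas
$$\iint\Bigl(\frac Ur+\mathbf 1_{\{U\leq2ar\}}\Bigr)\mathbf 1_{P_{z,r}}\,\frac{dz\,dr}{r^{n+2}}\lesssim1.$$
Also, $\iint\mathbf 1_{P_{z,r}}\,r^{-n-2}\,dz\,dr\leq C_a$ everywhere, and the relevant sets $P_{z,r}$ lie in $B_{1/\ve}$. By Lemma \ref{pack} and (c), we obtain
$$\log\frac1a\int\chi\,Y\Phi\geq\Bigl(c\log\frac1a-C\Bigr)\mathcal S-C_{a,s}\,\ve^2.$$
Fix $a$ so that $c\log(1/a)\geq2C$. Together with \eqref{upper}, this gives $\mathcal S\leq C_s(\ve^2+\ve\mathcal S)$. For small $\ve$ the last term can be absorbed.
\end{proof}

\section{Proof of the Main Lemma \ref{main}}\label{sec9}

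\subsection{The total flux}
By (b), (c) and the interior estimates, $|\nabla U-e|+\beta\lesssim\ve^2$ in $B_2\cap\{x>\ve\}$. By \eqref{drift}, the rest of $B_2\cap\supp\Xi$ has volume $O(\ve)$. Using \eqref{point} there, we get
$$\int\Xi\,|V\vphi_0|\leq C_s\ve^2,\qquad\int\Xi\,|\nabla U-e|\,|\nabla\vphi_0|\lesssim\ve.$$
By \eqref{divV}, \eqref{error} and Lemma \ref{square}, we have $|\int V\chi|\leq C_s\ve^2$. Since $\dv(\nabla U-e)=\LL U$, we also have $|\int(\nabla U-e)\cdot\nabla\chi|\lesssim\delta^2$. Therefore
\begin{equation}\label{total}
\int\vphi_0\,V\Xi\leq C_s\ve^2,\qquad\int\vphi_0\,(\nabla U-e)\cdot\nabla\Xi\lesssim\ve.
\end{equation}

\subsection{The measure of the bad lines}
Let $\mathsf{Bad}$ be the set of $y\in W\cap B_{1/2}$ with $\rho(y)>h_0$. Given $y\in\mathsf{Bad}$, choose $y'$ with $\rho(y')$ maximal subject to $d(z(y),z(y'))\leq200\rho(y')$. If $\rho(y'')>\rho(y')$, then $\rho(y')\leq\theta\rho(y'')$ and $d(z(y),z(y''))>200\rho(y'')$. So $y''$ does not contribute to $h$ on $B(z(y'),10\rho(y'))$. Hence
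\begin{equation}\label{hrho}
\tfrac9{10}\,\rho(y')\leq h\leq\rho(y')\quad\text{in }B(z(y'),10\rho(y')).
\end{equation}

By Vitali's covering lemma, there are finitely many such points $y_l$, with $\rho_l=\rho(y_l)$, for which the balls $B(z(y_l),10\rho_l)$ are disjoint and the balls $B(z(y_l),C\rho_l)$ cover $\{z(y):y\in\mathsf{Bad}\}$. The former balls lie in $B_1$. Projecting on $W$, we see that the outer measure of $\mathsf{Bad}$ is at most $C\mathsf T$, where $\mathsf T=\sum_l\rho_l^n$. Let $\mathsf T_j$ be the part of this sum corresponding to the lines which stop by (S$j$). By (c),
\begin{equation}\label{T3}
\mathsf T_3\lesssim\delta^{-1}\sigma(B_1)\leq\delta.
\end{equation}

Let $\zeta_l(p)=\vphi_1\bigl(D_{1/\rho_l}(z(y_l)^{-1}p)\bigr)$, and split
$$\vphi_0=\sum_l\zeta_l+\sum_i\psi_i\Bigl(\vphi_0-\sum_l\zeta_l\Bigr).$$
All the pieces are non-negative, and in the second sum only the indices $i\in J$ contribute to \eqref{total}. To $\zeta_l$ we assign the last flat triple of $y_l$, and to the $i$-th piece we assign the triple of Lemma \ref{pack}.

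Rescale each piece by its triple. By \eqref{hrho}, it then forms a normalized pair with the rescaled $\wt h$. The affine function of the triple differs from the one in Lemma \ref{side} by $O(C_A\ve)$, since both approximate $U$ on a common ball. So, by Lemma \ref{side}(ii) with $A\gg s^{-2}$, on the support of the piece we have $\Xi=0$ where $\ell_\nu\leq s^2$, and $\wh U=U$ where $\ell_\nu>s^2$. Thus Lemma \ref{flux} applies to every piece. Note that $1-\nu\cdot e\geq\eta^2/2$ in the case (S2). Summing, and using Lemma \ref{pack} and \eqref{total}, we get
$$c_0\,\ve\,\mathsf T_1-Cs\,\ve\,(1+\mathsf T)\leq C_s\,\ve^2,\qquad c\,\eta^2\,\mathsf T_2-Cs\,(1+\mathsf T)\leq C\ve.$$
Together with \eqref{T3}, this yields
$$\mathsf T\lesssim\eta^{-2}\bigl(s\,(1+\mathsf T)+C_s\ve\bigr).$$
Choosing first $s$ and then $\ve$ small enough, we make the outer measure of $\mathsf{Bad}$ at most $\frac12|W\cap B_{1/2}|$. Letting $h_0\to0$, we obtain the same bound for the set of all bad $y\in W\cap B_{1/2}$.

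\subsection{End of the proof}
Let $K$ be the compact set of the zeros $z\in\overline{B_1}$ of $U$ which satisfy \eqref{cone}. If $y\in W\cap B_{1/2}$ is good, then $z(y)\in K$. Indeed, $U(z(y))\lesssim r_k$ for all $k$, and for $r_{k+1}<|q|\leq r_k$ we have, by (F1) and \eqref{drift},
$$U(z(y)q)\geq\ell_{\nu_k}(q)-2C_1\ve r_k\geq\ell_e(q)-2\eta|q|.$$
Hence $\HH^n(K)\gtrsim|\pi(K)|\gtrsim1$.

Next, $\LL U(B(z,2r))\gtrsim r^n$ for $z\in K$ and $r\leq\ve$. Otherwise, a limit of functions of the form $U_{z,r}$ would be non-negative and harmonic in $B_2$, equal to $0$ at the origin, and at least $1/2$ at a point of $\overline{B_1}$. By \eqref{dens1}, it follows that $\LL U(K)\gtrsim1$. Since $\LL U(K\setminus\ZZ)\leq\delta^2$, the set $K$ meets $\ZZ$. \qed

\section{The key lemma about the Riesz transform}\label{sec10}

Let $u$ and $\mu$ be as in Theorem \ref{teo2}. Let $F\subset\{u=0\}$ be a compact set such that
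\begin{equation}\label{growth}
\mu(B(z,r))\leq C_Fr^n\quad\text{for all }z\in F\text{ and }0<r<1/C_F.
\end{equation}
We restrict $\mu$ to a relatively compact neighborhood of $F$. Then \eqref{growth} holds for all $r>0$, with a larger constant, and near $F$ we have
$$u(p)=u_0(p)-\int\EE(q^{-1}p)\,d\mu(q),$$
with $u_0$ harmonic. For the Green function this is just \eqref{green}.

By composing $\EE$ with a concave function, we obtain a smooth superharmonic function $\EE_1\leq\EE$ which equals $\EE$ outside $B_{1/4}$. Let $\EE_t=t^{1-n}\EE_1\circ D_{1/t}$ for $t>0$, and $\EE_0=\EE$. For $t>0$, the function $k_t=-\LL\EE_t$ is a smooth probability density supported in $\overline{B_{t/4}}$. With $d_q=d(q,F)$, we define the suppressed Riesz transform and the corresponding modification of $u$ by
$$\RR_F\mu(p)=\int(\nabla\EE_{d_q})(q^{-1}p)\,d\mu(q),\qquad U(p)=u_0(p)-\int\EE_{d_q}(q^{-1}p)\,d\mu(q).$$
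Thus $\RR_F\mu=\nabla u_0-\nabla U$ outside $F$.

\begin{keylemma}\label{key}
There is a neighborhood $O$ of $F$ such that $\RR_F\mu$ is bounded in $O\setminus F$. The function $U$ is non-negative, subharmonic and locally Lipschitz in $O$, vanishes on $F$, and is smooth in $O\setminus F$. Moreover, $(\LL U)|_F=\mu|_F$, and there is a finite measure $\sigma_0$ with $\sigma_0(F)=0$ such that
\begin{equation}\label{eqkey}
|X^I\LL U(p)|\leq C(I)\,r^{-n-1-|I|}\,\sigma_0(B(p,r))\quad\text{for }p\in O,\ 0<r\leq d_p/8.
\end{equation}
\end{keylemma}

\begin{proof}
Clearly $U$ is subharmonic and $U\geq u\geq0$. If $z\in F$, then $d(z,q)\geq d_q$ for every $q$, so $U(z)=u(z)=0$. We have
$$\LL U=\mu|_F+f,\qquad f(p)=\int_{F^c}k_{d_q}(q^{-1}p)\,d\mu(q).$$
Only the points $q$ with $d(p,q)\leq d_q/4$ contribute to $f(p)$. For them $d_q\approx d_p$ and $B(p,d_p/8)\subset B(q,d_q/2)$. So \eqref{eqkey} holds if $\sigma_0$ is the measure with density
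$$\int_{F^c}d_q^{-n-1}\,\mathbf 1_{B(q,d_q/2)}\,d\mu(q).$$
From \eqref{growth}, with constants depending on $F$, we also get
\begin{equation}\label{fbound}
|X^If(p)|\leq C(I)\,d_p^{-1-|I|},\qquad\LL U(B(z,r))\leq\mu(B(z,2r))\lesssim r^n\quad(z\in F).
\end{equation}

For $z\in F$ and small $r$, the function $U+\int_{B(z,2r)}\EE(q^{-1}\cdot)\,d\LL U(q)$ is harmonic in $B(z,2r)$, and it is at least $U\geq0$. By \eqref{fbound}, its value at $z$ is $O(r)$. Harnack's inequality gives $U\lesssim r$ in $B(z,r)$. Thus $U(p)\lesssim d_p$ near $F$. By \eqref{fbound} and the interior estimates in $B(p,d_p/2)$, we get $|\nabla U(p)|\lesssim1$ for $p\notin F$. These two bounds show that $\RR_F\mu$ is bounded and that $U$ is locally Lipschitz.
\end{proof}

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}\label{sec11}

Up to a $\mu$-null set, the set in Theorem \ref{teo2} is a countable union of compact sets $F$ which satisfy \eqref{growth} and on which $\Theta^*(\mu,\cdot)>0$. Fix one of them, and let $U$ and $\sigma_0$ be given by the Key Lemma. By \eqref{dens2}, $\mu|_F\ll\HH^n$.

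For $0<\eta<1/10$, let $F_\eta$ be the set of $z\in F$ for which there are a unit vector $\nu$ and $r>0$ such that
$$\ell_\nu(z^{-1}z')\leq2\eta\,d(z,z')\quad\text{for all }z'\in F\cap B(z,r).$$
This is a countable union of closed sets.

\begin{lemma}[Final Lemma]\label{final}
We have $\mu(F\setminus F_\eta)=0$.
\end{lemma}

\subsection{The maximal slope}
Suppose that $E_0=F\setminus F_\eta$ has positive measure. For positive rationals $\lambda$ and $\varrho$, let
$$E_{\lambda,\varrho}=E_0\cap\ZZ_{\lambda,\varrho}(U),\qquad\sigma_{\lambda,\varrho}=\sigma_0+(\LL U)|_{E_{\lambda,\varrho}^c}.$$
The measure $\sigma_{\lambda,\varrho}$ vanishes on $E_{\lambda,\varrho}$. By \eqref{dens1}, we can choose $z_*\in E_0$ such that $\Theta^*(\mu|_{F^c},z_*)=0$ and
\begin{equation}\label{zerodens}
\Theta^*(\sigma_{\lambda,\varrho},z_*)=0\quad\text{whenever }z_*\in E_{\lambda,\varrho}.
\end{equation}

A \emph{blow-up} is a locally uniform limit of functions $U_{z_*,r_j}$ with $r_j\to0$. Since $U$ is Lipschitz, the blow-ups form a compact set, which is invariant under rescaling about the origin. Some blow-up is not identically zero, because $\Theta^*(\LL U,z_*)\geq\Theta^*(\mu|_F,z_*)>0$. Let
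$$M=\max\{\lambda\geq0:\ v\geq\lambda\ell_\nu\text{ in $\G$ for some blow-up $v$ and some unit vector }\nu\}.$$

\begin{claim}\label{slope}
For each $\lambda>M$ there is a rational $\varrho>0$ with $z_*\in\ZZ_{\lambda,\varrho}(U)$. Moreover $M>0$, and some blow-up equals $M\ell_e$ in a half-space $\{\ell_e\geq0\}$.
\end{claim}

\begin{proof}
If the first assertion failed, some blow-up would satisfy $v\geq\lambda\ell_\nu$ in $B_1$. Blowing up once more, we would get the same inequality in $\G$, which is impossible.

By \eqref{zerodens} and Lemma \ref{super}, it follows that every blow-up $v$ is a $\lambda$-supersolution for each rational $\lambda>M$. So it is an $M$-supersolution. Also, $v$ is harmonic in $\{v>0\}$, by \eqref{zerodens} and because $U=0$ on $F$.

Take a blow-up $v\not\equiv0$. Its zero set is closed, non-empty and different from $\G$. By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}, a closed set is invariant under the flow of any smooth field which is tangent, at the contact points, to all the Euclidean balls touching the set from outside. Since horizontal curves connect $\G$, there is a Euclidean ball $\{|q-q_0|_E<r\}$ in $\{v>0\}$ which touches $\{v=0\}$ at a point $p$ where some $X_i$ is not tangent to it. Shrinking the ball, we may assume that $p$ is the only contact point. For large $K$, Hopf's barrier
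$$\vphi(q)=\exp(-K|q-q_0|_E^2)-\exp(-Kr^2)$$
satisfies $\LL\vphi>0$ near $p$, and $\nabla\vphi(p)\neq0$. By the maximum principle, $t\vphi\leq v$ near $p$ for some $t>0$. Hence $M\geq t|\nabla\vphi(p)|>0$.

Finally, take a blow-up $v$ and a unit vector $e$ with $v\geq M\ell_e$. In $\{\ell_e>0\}$, the function $v-M\ell_e$ is non-negative and harmonic. Suppose that it is positive there. The same barrier, for a ball tangent to $\{\ell_e=0\}$ at the origin, gives $v\geq M\ell_e+t\vphi$ near $0$. Equality holds at $0$, and $\nabla\vphi(0)$ is a positive multiple of $e$. This is impossible for an $M$-supersolution. So $v=M\ell_e$ in the half-space.
\end{proof}

\subsection{Proof of Lemma \ref{final}}
Let $C_0\geq1$ be a Lipschitz constant for $U/M$ near $z_*$, and let the $K_j$ be given by \eqref{eqkey}. Let $\ve$ be the number provided by the Main Lemma. Choose a rational $\lambda\in(M,(1+\ve^2)M)$, and then a rational $\varrho$ with $z_*\in E_{\lambda,\varrho}$.

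Rescale $U/M$, $\sigma_{\lambda,\varrho}/M$ and $E_{\lambda,\varrho}$ about $z_*$, along radii $r_j\to0$ which produce the blow-up in Claim \ref{slope}. We apply the Main Lemma to the rescaled objects, with $\varrho\min(1,1/M)$ in place of $\varrho$. Hypothesis (a) holds by definition. Hypothesis (b) follows from \eqref{eqkey}, because $U(p)/M\leq C_0d_p$. Hypothesis (c) holds for large $j$, by \eqref{zerodens} and Claim \ref{slope}.

We obtain a point $z\in E_0$ such that $U(zq)>0$ for all small $q$ with $\ell_e(q)>2\eta|q|$. Since $U=0$ on $F$, this means that $z\in F_\eta$, a contradiction. \qed

\subsection{Proof of Theorem \ref{teo2}}
By Lemma \ref{final}, $\mu$-almost every $z\in F$ belongs to $F_{1/j}$ for all $j>10$. Taking a limit point of the corresponding unit vectors, we find $\nu(z)$ such that
$$\max\bigl(\ell_{\nu(z)}(z^{-1}z'),0\bigr)=o(d(z,z'))\quad\text{as }z'\to z,\ z'\in F.$$
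The set of pairs $(z,\nu)$ with this property is Borel, so $\nu(z)$ can be chosen $\mu$-measurable. By the theorems of Lusin and Egorov, $\mu$-almost all of $F$ is covered by countably many compact sets $F'$ on which $\nu$ is continuous and the above estimate is uniform.

We have $\ell_\nu(z'^{-1}z)=-\ell_\nu(z^{-1}z')$. So, exchanging the roles of $z$ and $z'$, we get $|\ell_{\nu(z)}(z^{-1}z')|=o(d(z,z'))$ uniformly on $F'$. By Subsection \ref{subrect}, $F'$ is contained in an intrinsic $C^1$ hypersurface. \qed

\subsection{Proof of Theorem \ref{teo1}}
Suppose that $\omega|_E\ll\HH^n|_E$. By \eqref{dens1}, the subset of $E$ where $\Theta^*(\omega,\cdot)=\infty$ is $\HH^n$-null, and hence $\omega$-null. The subset where $\Theta^*(\omega,\cdot)=0$ is $\omega$-null by \eqref{dens2}, because $\HH^n(E)<\infty$. Recall also that the Green function \eqref{green} vanishes $\omega$-almost everywhere. So (a) follows from Theorem \ref{teo2}, applied to $u=G$ in $\G\setminus\{p_0\}$.

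For (b), by the Lebesgue decomposition there is a Borel set $E'\subset E$ with $\HH^n(E\setminus E')=0$ and $\omega|_{E'}\ll\HH^n|_{E'}$. By (a), $\omega|_{E'}$ is concentrated on countably many intrinsic $C^1$ hypersurfaces. Since $\HH^n|_{E'}\ll\omega|_{E'}$, the same is true of $\HH^n|_E$. \qed

\end{document}
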